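# Differentiable limit sets in flag manifolds and pseudo-hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limit set of a Zariski dense subgroup of a semisimple Lie group is never a proper $C^2$ submanifold of a flag manifold. For simple groups, we determine exactly which flag manifolds contain a proper $C^1$ limit set. It follows that a hyperbolic group admitting an Anosov representation with $C^2$ limit set is, up to finite kernel, a uniform rank-one lattice. We also show, in every signature and dimension, that a $C^1$ limit set of an $\mathbf H^{p,q-1}$-convex cocompact group is either totally null or comes from an explicit homogeneous model. This settles Bogachev's $C^1$-rigidity conjecture: it is false in exactly eight signatures and true in all others.

## 1. Introduction

Let $G$ be a connected linear semisimple Lie group without compact factors, and let $P=P_\theta$ be the parabolic subgroup attached to a set $\theta$ of simple restricted roots. Maximal parabolics correspond to singletons. A subgroup $\Gamma<G$ that is Zariski dense over $\mathbb R$ has a unique minimal closed invariant set $\Lambda_P\subset G/P$, its *limit set*.

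In higher rank this set can be a proper $C^1$ submanifold. This happens for divisible convex sets [Ben04] and for hyperconvex representations [PSW, ZZ]. We ask where it can happen, and whether more regularity is possible.

### Previous results

- Benoist [Ben04] proved that a divisible convex set with $C^2$ boundary is an ellipsoid. Potrie–Sambarino [PS] proved that a Hitchin representation with $C^\infty$ limit curve is Fuchsian.
- Zimmer [Zi] proved that a projective Anosov group that is Zariski dense in $\mathrm{PGL}_d(\mathbb R)$, $d>2$, does not have a $C^2$ limit set. For other Zariski closures he obtained an eigenvalue identity, assuming that a certain exterior power is irreducible.
- For general Zariski dense groups, proper $C^r$ limit sets were excluded for some large $r=r(G)$ by Edwards–Lee–Oh [ELO, Lemma 2.11]. In rank one, Winter [Wi] obtained $r=2$, and $r=1$ for $\mathrm{SO}(n,1)$. See [COZ, Remark 1.6].
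- Canary–Oh–Zimmer [COZ, Theorem 1.5] excluded $C^1$ limit sets of Zariski dense discrete groups for non-maximal $P$, provided that the limit set injects into two different minimal flag manifolds.

Now let $\rho:\Gamma\to\mathrm{PO}(p,q)$ be $\mathbf H^{p,q-1}$-convex cocompact with $\partial\Gamma\cong S^{p-1}$. These representations form the higher higher Teichmüller spaces of [BK]. Call $\rho$ *Fuchsian* if it preserves a totally geodesic $\mathbf H^p$. Bogachev [Bog, Conjecture 1.1] conjectured that for $p>q\ge2$, a $C^1$ limit set forces $\rho$ to be Fuchsian. This was known for $q=2$ [GM], for spacelike limit sets (Monclair; see [Bog, §3.1]), and for $q=3$ or $p$ odd [Bog].

### New results

In the first two theorems $\Gamma$ need not be Anosov, finitely generated or discrete.

**Theorem A.** *Let $\Gamma<G$ be Zariski dense. If $\Lambda_P$ is a $C^2$ submanifold of $G/P$, then $\Lambda_P=G/P$.*

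**Theorem B.** *Let $G$ be simple. The following are equivalent.*

1. *Some Zariski dense subgroup of $G$ has a proper $C^1$ submanifold of $G/P_\theta$ as its limit set.*
2. *$G$ has real rank at least two, $\theta=\{\alpha\}$ is a singleton, and $\dim\mathfrak g_\alpha=1$.*

For example, $C^1$ rigidity holds for every non-maximal parabolic. It also holds for every flag manifold of a rank-one group, of a complex simple group, of $\mathrm{SL}_n(\mathbb H)$, of $\mathrm{Sp}(p,q)$, and of $\mathrm{SU}(p,q)$ with $p\ne q$.

The next statement makes no assumption on the Zariski closure. All hyperbolic groups in this paper are non-elementary.

**Corollary C.** *Suppose a hyperbolic group $\Gamma$ has an Anosov representation whose limit set is a $C^2$ submanifold. Then $\Gamma$ acts properly and cocompactly by isometries on a rank-one symmetric space.*

*If the representation is projective Anosov and irreducible, then the identity component of its Zariski closure is simple of rank one, and the limit set is an orbit of that group.*

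To state the pseudo-hyperbolic results, let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $n\ge2$, or let $\mathbb K=\mathbb O$ and $n=2$. Put $d=\dim_{\mathbb R}\mathbb K$ and
$$V^n_{\mathbb K}=\mathbb K^n\oplus\mathrm{Herm}_n(\mathbb K),\qquad \Lambda^n_{\mathbb K}=\{[u:uu^*]:|u|=1\}\subset\mathbb P(V^n_{\mathbb K}).$$
Give $V^n_{\mathbb K}$ the quadratic form $(u,S)\mapsto 2|u|^2-|S|^2-(\operatorname{tr}S)^2$, where $|S|^2=\sum|S_{ij}|^2$. Its signature is $\big(dn,\ n+dn(n-1)/2\big)$.

A submanifold of $\partial\mathbf H^{p,q-1}$ is *null* if the conformal metric vanishes identically on it.

**Theorem D.** *Let $\rho:\Gamma\to\mathrm{PO}(p,q)$ be $\mathbf H^{p,q-1}$-convex cocompact. Suppose its limit set $\Lambda$ is a $C^1$ submanifold, of any dimension. Let $W$ be the span of $\Lambda$ and $V=W/(W\cap W^\perp)$. Then $\Lambda$ embeds in $\mathbb P(V)$, and exactly one of the following holds.*

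- *(a) $\Lambda$ is null, and $\dim\Lambda\le q-2$.*
- *(b) $(V,\Lambda)\cong(\mathbb R^{n,1},\partial\mathbf H^n)$.*
- *(c) $(V,\Lambda)\cong(V^n_{\mathbb K},\Lambda^n_{\mathbb K})$ with $\mathbb K=\mathbb C$, $\mathbb H$ or $\mathbb O$.*

*In cases (b) and (c), $\Gamma$ acts properly and cocompactly on the corresponding real, complex, quaternionic or octonionic hyperbolic space.*

**Corollary E.** *Let $p,q\geq2$, and let $\rho$ be $\mathbf H^{p,q-1}$-convex cocompact with $\partial\Gamma\cong S^{p-1}$.*

1. *Suppose $p\ge q$ and $\Lambda$ is $C^1$. Then either $\rho$ is Fuchsian, or $p=2d$ with $d\in\{2,4,8\}$, $q\ge d+2$, and up to $\mathrm{PO}(p,q)$*
$$\Lambda=\big\{[\,u:\tfrac12h(u):\tfrac{\sqrt3}2:0:\dots:0\,]: u\in S^{2d-1}\big\},$$
*where $h:S^{2d-1}\to S^d$ is the Hopf fibration. All these cases occur.*
2. *Bogachev's conjecture is false for $(p,q)=(8,6),(8,7),(16,10),\dots,(16,15)$, and true for all other $p>q\ge2$.*
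3. *For arbitrary $p,q$, if $\Lambda$ is $C^2$, then either $\rho$ is Fuchsian or $(W,\Lambda)\cong(V^n_{\mathbb K},\Lambda^n_{\mathbb K})$ with $p=dn$.*

The homogeneous models themselves are not new. Rank-one lattices composed with proximal orthogonal representations are a known source of examples [DGK18, §7], and the example in $\mathrm{PO}(4,4)$ was studied by Monclair (see [Li]).

Null limit sets exist and are flexible. The sphere $\Lambda^p_{\mathbb R}$ is null, and the limit set stays $C^1$ under small deformations of the representation [PSW, ZZ]. We do not decide whether null $C^1$ limit spheres of dimension $p-1$ exist when $p<q<p(p+1)/2$.

All the proofs start from Proposition 1, which says that the tangent spaces of a $C^1$ limit set are translates of a single subspace invariant under a minimal parabolic. The limit set therefore solves a $G$-invariant first-order differential equation.

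## 2. Preliminaries

Fix an Iwasawa decomposition $G=KAN$ and the minimal parabolic $B=MAN$. Let $N^-$ be the opposite of $N$. Let $\Sigma$ be the set of restricted roots, and write $m_\beta=\dim\mathfrak g_\beta$ and $\mathfrak g_0=\mathfrak m\oplus\mathfrak a$. For standard structure theory see [Kn].

Every nonzero $Y\in\mathfrak g_\delta$ lies in an $\mathfrak{sl}_2$-triple, which acts on $\bigoplus_j\mathfrak g_{\beta+j\delta}$. For $\beta\in\Sigma\cup\{0\}$ this gives:

**(R1)** The map $\operatorname{ad}Y:\mathfrak g_\beta\to\mathfrak g_{\beta+\delta}$ is injective if $(\beta,\delta)<0$ and surjective if $(\beta,\delta)\ge0$.

Taking $\beta=0$ shows that each root space is an irreducible $\mathfrak g_0$-module. Hence:

**(R2)** $[\mathfrak g_\beta,\mathfrak g_\delta]=\mathfrak g_{\beta+\delta}$ whenever $\beta,\delta,\beta+\delta\in\Sigma$.

Define $H\in\mathfrak a$ by $\alpha(H)=1$ for $\alpha\in\theta$ and $\alpha(H)=0$ for the other simple roots. The *level* of a root $\beta$ is $\beta(H)$. Let $\mathfrak g^j$ be the $j$-eigenspace of $\operatorname{ad}H$. Then
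$$\mathfrak p=\bigoplus_{j\ge0}\mathfrak g^j,\qquad \mathfrak u=\bigoplus_{j>0}\mathfrak g^j,\qquad \mathfrak u^-=\bigoplus_{j<0}\mathfrak g^j,\qquad P=LU,\quad L=Z_G(H).$$
The simple root spaces generate $\mathfrak n$, so $\mathfrak g^1$ generates $\mathfrak u$, and we have:

**(R3)** A root of level at least two is a sum of two roots of positive level. A non-simple root of level one is the sum of a root of level one and a simple root of level zero.

We use three known facts about a Zariski dense subgroup $\Gamma<G$.

**(F1)** [Ben97] $\Gamma$ has a unique minimal set $\Lambda_P$ in $G/P$. In particular $\Lambda_B$ projects onto $\Lambda_P$.

The set $\Lambda_P$ is Zariski dense in $G/P$. So is each of its nonempty open subsets, because finitely many translates of such a subset cover $\Lambda_P$.

**(F2)** [Ben97] The limit cone of $\Gamma$ has nonempty interior. Thus $\Gamma$ contains a conjugate of $m\exp Z$, with $m\in M$ and with $Z$ in the open Weyl chamber outside any prescribed finite union of hyperplanes.

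**(F3)** [GR] $\Gamma$ has only finitely many minimal sets in $G/AN$.

The right action of $M$ permutes these disjoint compact sets, so the identity component $M^\circ$ preserves each of them.

## 3. Tangent spaces, and the proof of Theorem A

In this section $\Gamma<G$ is Zariski dense and $\Lambda=\Lambda_P$ is a $C^1$ submanifold. Its dimension is constant by minimality.

**Proposition 1.** *There is a $B$-invariant subspace $\mathfrak t\subset\mathfrak g$, equal to the sum of $\mathfrak p$ and some root spaces, such that*
$$T_{gP}\Lambda=g_*(\mathfrak t/\mathfrak p)\qquad\text{whenever } gB\in\Lambda_B.$$

*Proof.* For $x=gB\in\Lambda_B$, let $\mathfrak t_x$ be the set of elements of $\mathfrak g$ whose vector field on $G/P$ is tangent to $\Lambda$ at $gP$. The map $x\mapsto\mathfrak t_x$ is continuous and $\Gamma$-equivariant. Its graph $\mathcal Y\subset G/B\times\mathrm{Gr}(\mathfrak g)$ is therefore a compact minimal set.

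We first find a point of $\mathcal Y$ fixed by a conjugate of $AN$. This step is in the spirit of [BQ].

Embed $G/B\times\mathrm{Gr}(\mathfrak g)$ equivariantly in a projective space by the Plücker and Segre maps. The span $\mathcal V$ of $\mathcal Y$ is a $G$-module, by Zariski density. By (F2), choose $\gamma=g\,m\exp(Z)\,g^{-1}\in\Gamma$ such that the weights of $\mathcal V$ take distinct values on $Z$. Let $\mu$ be the weight with the largest value. Then $\mathfrak n\mathcal V_\mu=0$.

Some $y\in\mathcal Y$ has a nonzero component in $g\mathcal V_\mu$. The sequence $\gamma^ny$ accumulates at a point of $\mathcal Y\cap g\mathbb P(\mathcal V_\mu)$, and this point is fixed by $gANg^{-1}$. The only fixed point of $N$ in $G/B$ is $eB$. So our point is $g\cdot(eB,\mathfrak t)$, where $\mathfrak t\supset\mathfrak p$ is $AN$-invariant.

Consider the equivariant map
$$\Phi:G/AN\to G/B\times\mathrm{Gr}(\mathfrak g),\qquad gAN\mapsto(gB,\operatorname{Ad}(g)\mathfrak t).$$
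The nonempty compact invariant set $\Phi^{-1}(\mathcal Y)$ contains a minimal set $\mathcal Y'$, and $\Phi(\mathcal Y')=\mathcal Y$.

Let $gAN\in\mathcal Y'$ and $m\in M^\circ$. By (F3), both $(gB,\operatorname{Ad}(g)\mathfrak t)$ and $(gB,\operatorname{Ad}(gm)\mathfrak t)$ lie in $\mathcal Y$. Since $\mathcal Y$ is a graph, $\operatorname{Ad}(m)\mathfrak t=\mathfrak t$.

Thus $\mathfrak t$ is $\mathfrak g_0$-invariant, so it is the sum of $\mathfrak p$ and some root spaces. It is then invariant under $M$, and hence under $B$. The formula follows from $\Phi(\mathcal Y')=\mathcal Y$. ∎

**Lemma 2.** *The largest $P$-invariant subspace $\mathfrak r$ of $\mathfrak t$ is a subalgebra. If $\mathfrak t$ itself is $P$-invariant, then $\Lambda=G/P$.*

*Proof.* Let $\widehat\Lambda\subset G$ be the preimage of $\Lambda$. It is a closed $C^1$ submanifold. The set $R=\{g:\widehat\Lambda g=\widehat\Lambda\}$ is a closed subgroup containing $P$, so it is parabolic.

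By Proposition 1, the tangent spaces of $\widehat\Lambda$, left-translated to $e$, are exactly the spaces $\operatorname{Ad}(p)\mathfrak t$ with $p\in P$. So $\mathfrak r$ consists of the left-invariant vector fields that are everywhere tangent to $\widehat\Lambda$.

The flow of a smooth vector field tangent to a closed $C^1$ submanifold preserves it. This follows from Peano's existence theorem in the submanifold and uniqueness in the ambient manifold. Hence $\mathfrak r=\operatorname{Lie}(R)$.

If $\mathfrak r=\mathfrak t$, the cosets of $R$ contained in $\widehat\Lambda$ are open in $\widehat\Lambda$. Then $\Lambda_R=\widehat\Lambda/R$ is compact and discrete, so finite. It is Zariski dense in $G/R$, so $R=G$. ∎

**Proof of Theorem A.** Let $Q$ be the stabilizer of $\mathfrak t$ in $P$. It contains $B$, so it is parabolic. The $G$-orbit of $\mathfrak t/\mathfrak p$ in the Grassmann bundle of $T(G/P)$ is an embedded copy of $G/Q$. By Proposition 1, the Gauss map $x\mapsto T_x\Lambda$ takes values in this orbit and has image $\Lambda_Q$.

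Since $\Lambda$ is $C^2$, the Gauss map is $C^1$. So $\Lambda_Q$ is a $C^1$ submanifold of $G/Q$, and it projects diffeomorphically onto $\Lambda$.

Apply Proposition 1 to $\Lambda_Q$. We obtain a $B$-invariant subspace $\mathfrak t'$, equal to the sum of $\mathfrak q$ and some root spaces, such that $\mathfrak t'/\mathfrak q\to\mathfrak t/\mathfrak p$ is an isomorphism. Comparing root spaces gives
$$\mathfrak t'=\mathfrak q\oplus(\mathfrak t\cap\mathfrak u^-).$$

The group $Q\cap K$ is contained in $L$. It therefore preserves $\mathfrak u^-$ as well as $\mathfrak q$ and $\mathfrak t$, so it preserves $\mathfrak t'$. Since $Q=(Q\cap K)AN$, the subspace $\mathfrak t'$ is $Q$-invariant. Lemma 2 gives $\Lambda_Q=G/Q$, and hence $\Lambda=G/P$. ∎

## 4. Proof of Theorem B

In §§4.1–4.2 we keep the hypotheses of §3. Write
$$\mathfrak t=\mathfrak p\oplus\mathfrak s,\qquad \mathfrak s=\bigoplus_{\beta\in\Psi}\mathfrak g_{-\beta}\subset\mathfrak u^-.$$
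After conjugating $\Gamma$, assume $eB\in\Lambda_B$. Identify $U^-=\exp\mathfrak u^-$ with the open cell $U^-P/P$, and use exponential coordinates on it.

For $u\in\Lambda\cap U^-$, let $\mathfrak s_u\subset\mathfrak u^-$ be the left translate of $T_u\Lambda$. It depends continuously on $u$, and $\mathfrak s_e=\mathfrak s$. There is $p\in P=LU$ with $upB\in\Lambda_B$, and $U$ preserves $\mathfrak t$. Therefore
$$\mathfrak s_u\in\mathcal O:=\operatorname{Ad}(L)\,\mathfrak s. \tag{1}$$

Since $L\cap B$ preserves $\mathfrak s$, the orbit $\mathcal O$ is a compact submanifold of the Grassmannian, and $\operatorname{Ad}(L\cap N^-)\mathfrak s$ is open in it. Its tangent space at $\mathfrak s$ consists of the maps
$$\phi_Y:\mathfrak s\to\mathfrak u^-/\mathfrak s,\qquad X\mapsto[Y,X]\bmod\mathfrak s\qquad(Y\in\mathfrak g^0).$$

### 4.1. Three consequences of (1)

**Lemma 3.** *The space $\mathfrak s$ is a subalgebra. If $\beta_1,\beta_2$ are roots of positive level and $\beta_1+\beta_2\in\Sigma$, then*
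$$\beta_1+\beta_2\in\Psi\iff\beta_1\in\Psi\text{ and }\beta_2\in\Psi. \tag{2}$$

*Proof.* For $t>0$, the element $a_t=\exp(-tH)$ acts on $U^-$ as an expanding automorphism. It is central in $L$, so it fixes every point of $\mathcal O$. Hence the left-translated tangent space of $a_t\Lambda$ at $u$ is $\mathfrak s_{a_t^{-1}ua_t}$. As $t\to\infty$, this tends to $\mathfrak s$ uniformly for $u$ in compact sets.

Fix a small box around $e$ and let $t$ be large. Inside the box, the closed submanifold $a_t\Lambda$ has slope at most one over $\mathfrak s$. Lifting radial segments shows that its sheet through $e$ is the graph of a $C^1$ map $f_t$ on a ball in $\mathfrak s$ independent of $t$.

These maps satisfy $Df_t(x)=\Theta(x,f_t(x))+o(1)$ uniformly, where the smooth function $\Theta$ describes the left-invariant distribution defined by $\mathfrak s$. By Arzelà–Ascoli, a subsequence converges in $C^1$ to a solution of $Df=\Theta(x,f)$. This solution is smooth, and its graph is an integral manifold of the distribution. So $\mathfrak s$ is a subalgebra.

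Together with (R2), this gives "$\Leftarrow$" in (2). The other implication follows from (R2) and the $\mathfrak n$-invariance of $\mathfrak t$. ∎

The next lemma is the classical regularity argument for elliptic differential inclusions.

**Lemma 4.** *If no $\phi_Y$ has rank one, then $\Lambda$ is $C^2$.*

*Proof.* By minimality it suffices to work near $e$. There $\Lambda$ is the graph of a $C^1$ map $f$ from $\mathfrak s$ to a complement, with $f(0)=0$ and $Df(0)=0$.

Local equations for $\mathcal O$ turn (1) into a smooth system $F(x,f,Df)=0$. The linear map $\mathcal A=\partial_3F(0,0,0)$ has kernel $\{\phi_Y:Y\in\mathfrak g^0\}$.

This kernel contains no rank-one map, so the operator $w\mapsto\mathcal A\,Dw$ has injective symbol. Thus $Dw$ is obtained from $\mathcal A\,Dw$ by a Fourier multiplier that is homogeneous of degree zero and smooth away from the origin. For compactly supported $w$, the Calderón–Zygmund and Schauder estimates give
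$$\|Dw\|\le C\|\mathcal A\,Dw\| \tag{3}$$
in each $L^s$ norm, $1<s<\infty$, and in each Hölder seminorm of exponent in $(0,1)$.

A difference quotient $w_h$ of $f$ solves an equation $\mathcal A_h(x)Dw_h=b_h(x)$. Here $w_h$ and $b_h$ are bounded uniformly in $h$. Since $Df$ is continuous, $\mathcal A_h$ is uniformly close to $\mathcal A$ on a small ball.

Apply (3) to $\eta w_h$, where $\eta$ is a cutoff supported in that ball, and absorb the term $(\mathcal A-\mathcal A_h)D(\eta w_h)$ on the left. This bounds $Dw_h$ locally in $L^s$. Taking $s>\dim\mathfrak s$ gives $f\in W^{2,s}\subset C^{1,\varepsilon}$ near $0$.

Now $\mathcal A_h$, $b_h$ and $w_h$ are uniformly bounded in $C^{\varepsilon}$. The same absorption, on a smaller ball and in the Hölder seminorm, bounds $Dw_h$ in $C^\varepsilon$. So $f\in C^{2,\varepsilon}$ near $0$. ∎

**Lemma 5.** *Let $\alpha_0,\dots,\alpha_r$, with $r\ge1$, be a path in the Dynkin diagram that meets $\theta$ exactly in its endpoints. Then $\tau=\alpha_0+\dots+\alpha_r$ belongs to $\Psi$.*

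*Proof.* Let $\mathfrak i\subset\mathfrak u^-$ be the sum of those root spaces $\mathfrak g_{-\beta}$ for which $\beta$ is not coefficientwise at most $\tau$. It is an ideal of $\mathfrak n^-$, and
$$\mathfrak u^-/\mathfrak i=\mathfrak x\oplus\mathfrak y\oplus\mathfrak g_{-\tau},\qquad \mathfrak x=\bigoplus_{i<r}\mathfrak g_{-(\alpha_0+\dots+\alpha_i)},\quad \mathfrak y=\bigoplus_{i>0}\mathfrak g_{-(\alpha_i+\dots+\alpha_r)}.$$
The only nontrivial bracket in this quotient is a bilinear map $\omega:\mathfrak x\times\mathfrak y\to\mathfrak g_{-\tau}$. It is nonzero by (R2). The group $L\cap N^-$ acts on the quotient by automorphisms preserving the three summands. Let $x:U^-\to\mathfrak x$ and $y:U^-\to\mathfrak y$ be the homomorphisms induced by the projections.

Suppose $\tau\notin\Psi$. The image of $\mathfrak s$ in the quotient is then $\mathfrak s_1\oplus\mathfrak s_2$, with $\mathfrak s_1\subset\mathfrak x$ and $\mathfrak s_2\subset\mathfrak y$. Lemma 3 gives $\omega(\mathfrak s_1,\mathfrak s_2)=0$. By (1), for each $u\in\Lambda$ near $e$ there is $l\in L\cap N^-$ such that
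$$(dx,dy)(T_u\Lambda)=l\mathfrak s_1\times l\mathfrak s_2,\qquad\omega(l\mathfrak s_1,l\mathfrak s_2)=0.$$

By the constant rank theorem, $x$ and $y$ map a neighbourhood of $e$ in $\Lambda$ into $C^1$ submanifolds $S_1,S_2$ through $0$, with $\dim S_i=\dim\mathfrak s_i$. Moreover $(x,y)$ is a submersion to $S_1\times S_2$.

Hence $\omega(T_aS_1,T_bS_2)=0$ for *all* pairs $(a,b)\in S_1\times S_2$ near $(0,0)$. Integrating along paths from $0$ in each factor gives $\omega(a,b)=0$. So the nonzero polynomial map $\omega(x,y)$ vanishes on a nonempty open subset of $\Lambda$. This contradicts Zariski density. ∎

### 4.2. Proof that (1) implies (2) in Theorem B

Suppose $\Lambda\ne G/P$. By Theorem A and Lemma 4, some $\phi_Y$ has rank one.

An extreme $A$-weight component of $\phi_Y$ is a limit of rescaled $A$-conjugates of $\phi_Y$, so it also has rank one. Since $\mathfrak g_0$ preserves $\mathfrak s$, we may assume $Y\in\mathfrak g_{-\delta}$ for a root $\delta$ of level zero. There are then roots of both zero and positive level, so $G$ has rank at least two.

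By (R1),
$$1=\operatorname{rank}\phi_Y=\sum_{\beta\in\Psi,\ \beta+\delta\in\Sigma\setminus\Psi}\min(m_\beta,m_{\beta+\delta}).$$
So exactly one root $\beta$ occurs in this sum. Put $\beta'=\beta+\delta\notin\Psi$. One of $\beta,\beta'$ has multiplicity one, and
$$[Y,\mathfrak g_{-\beta_1}]\subset\mathfrak s\qquad\text{for all }\beta_1\in\Psi\setminus\{\beta\}. \tag{4}$$

*Step 1: $\beta$ and $\beta'$ have level one.* Otherwise (R3) and (2) give $\beta=\beta_1+\beta_2$ with $\beta_1,\beta_2\in\Psi$. By (R2), (4), Lemma 3 and the Jacobi identity, $[Y,\mathfrak g_{-\beta}]\subset\mathfrak s$. This contradicts the choice of $\beta$.

*Step 2: some root in $\theta$ has multiplicity one.* By Step 1 there are roots of level one and multiplicity one. Let $\beta_0$ be one of least height.

If $\beta_0$ is not simple, (R3) gives a simple root $\delta_0$ of level zero with $\beta_0-\delta_0\in\Sigma$. The lowest root of the $\delta_0$-string through $\beta_0$ has level one and smaller height. By $\mathfrak{sl}_2$-theory its multiplicity is at most $m_{\beta_0}$, a contradiction. So $\beta_0\in\theta$.

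*Step 3: $\theta$ is a singleton.* The support of $\beta'$ is connected and contains exactly one element $\alpha_0$ of $\theta$. Suppose $|\theta|\ge2$. The Dynkin diagram is a tree, since $G$ is simple. Let $\alpha_0,\dots,\alpha_r$ be the path to a nearest other element of $\theta$.

This path meets the support of $\beta'$ in an initial segment $\alpha_0,\dots,\alpha_i$ with $i<r$. Put $\beta_2=\alpha_{i+1}+\dots+\alpha_r$. By Lemma 5 and (2), $\beta_2\in\Psi$. Also $\beta_2\ne\beta$, because $\beta$ involves $\alpha_0$. The supports of $\beta'$ and $\beta_2$ are disjoint and adjacent, so $(\beta',\beta_2)<0$.

Choose $X\in\mathfrak g_{-\beta}$ with $[Y,X]\ne0$, and a nonzero $X_2\in\mathfrak g_{-\beta_2}$. Then
$$[[Y,X],X_2]=[Y,[X,X_2]]-[X,[Y,X_2]].$$
The left side is nonzero by (R1). The right side lies in $\mathfrak s$ by (4) and Lemma 3. So $\beta'+\beta_2\in\Psi$, and (2) gives $\beta'\in\Psi$, a contradiction. ∎

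### 4.3. Proof that (2) implies (1) in Theorem B

We use the following result [ZZ, Theorem 1.1 and Remark 1.2]; see also [PSW]. Suppose a representation of a closed surface group in $\mathrm{PGL}_D(\mathbb R)$ is $P_1$- and $P_2$-Anosov, and that $\xi^1(x)+\xi^1(y)+\xi^{D-2}(z)$ is a direct sum for all distinct boundary points $x,y,z$. Then its projective limit set is a $C^1$ circle. These hypotheses are open conditions.

Let $h\in\mathfrak a$ take the value $2$ on every simple root. Choose $\mathfrak{sl}_2$-triples $(e_\beta,h_\beta,f_\beta)$ for the simple roots, and write $h=\sum c_\beta h_\beta$. Then $(\sum e_\beta,\,h,\,\sum c_\beta f_\beta)$ is an $\mathfrak{sl}_2$-triple. It defines a homomorphism $\iota:\mathrm{SL}_2(\mathbb R)\to G$.

Let $v$ span $\bigwedge^{\dim\mathfrak u}\mathfrak u$, and let $V\subset\bigwedge^{\dim\mathfrak u}\mathfrak g$ be the $G$-module it generates. Then $G[v]\cong G/P$, and $V$ is generated from $v$ by $\mathfrak u^-$.

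Write $hv=\nu v$. Since $G$ is simple of rank at least two, $\mathfrak u$ contains roots of heights one and two, so $\nu\ge6$. The only root of height one in $\mathfrak u$ is $\alpha$, and $m_\alpha=1$. So the eigenvalues $\nu$ and $\nu-2$ of $h$ are simple. As an $\mathrm{SL}_2(\mathbb R)$-module,
$$V=\mathrm{Sym}^\nu\mathbb R^2\oplus V',$$
where all weights of $V'$ have absolute value at most $\nu-4$.

Let $S$ be a closed surface of genus $\dim\mathfrak g_0\geq 2$. Let $\rho_0$ be the composition of $\iota$ with a Fuchsian representation of $\pi_1S$ lifted to $\mathrm{SL}_2(\mathbb R)$. On $V$ it is $P_1$- and $P_2$-Anosov, with
$$\xi^1(x)=\mathbb Rx^\nu,\qquad \xi^{D-2}(z)=z^2\,\mathrm{Sym}^{\nu-2}\mathbb R^2\oplus V'.$$
For distinct $x,y,z$, no nonzero combination of $x^\nu$ and $y^\nu$ is divisible by $z^2$. So all representations into $G$ near $\rho_0$ have a $C^1$ limit circle. This circle lies in the closed orbit $G/P$, which has dimension at least two.

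It remains to find a Zariski dense representation near $\rho_0$. We use bending; compare [KP].

Let $(Y_i)$ be a basis of $\mathfrak g_0$ made of elements of $\mathfrak m$ and of $\mathfrak a$. Choose the same number of disjoint simple closed curves $c_i$ with connected complement $S'$. Then $\pi_1S$ is an iterated HNN extension of $\pi_1S'$, with relations $s_ic_is_i^{-1}=c_i'$.

The eigenvalues of $\operatorname{ad}h$ are even, so $\iota(-1)$ is central. Thus $\rho_0(c_i)$ commutes with $k_i\exp(\mathfrak g_0)k_i^{-1}$ for some $k_i\in\iota(\mathrm{SL}_2(\mathbb R))$. Define $\rho_t=\rho_0$ on $\pi_1S'$, and
$$\rho_t(s_i)=\rho_0(s_i)\,k_i\exp(tY_i)k_i^{-1}.$$

The Zariski closure of $\rho_t(\pi_1S)$ contains $\iota(\mathrm{SL}_2(\mathbb R))$, because $\pi_1S'$ is non-elementary. It therefore contains each $\exp(tY_i)$. For $t$ outside a countable set, it contains each $\exp(\mathbb RY_i)$.

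Its Lie algebra is then an $\mathfrak{sl}_2$-submodule of $\mathfrak g$ containing $\mathfrak g_0=\ker\operatorname{ad}h$. All weights of $\mathfrak g$ are even, so this submodule is $\mathfrak g$. ∎

## 5. Anosov representations

A projective Anosov representation $\rho$ of a hyperbolic group $\Gamma$ has continuous equivariant maps $\xi$ and $\xi^*$ from $\partial\Gamma$ to lines and to hyperplanes, with the following properties [GW].

- $\xi(x)\subset\xi^*(y)$ if and only if $x=y$.
- If $\gamma$ has infinite order, then $\rho(\gamma)$ is proximal, with attracting line $\xi(\gamma^+)$ and repelling hyperplane $\xi^*(\gamma^-)$.

Let $\Lambda=\xi(\partial\Gamma)$ and let $W$ be its span. Put
$$W_0=W\cap\bigcap_y\xi^*(y),\qquad V=W/W_0.$$
Take the preimage in $\mathrm{SL}^\pm(V)$ of the image of $\Gamma$ in $\mathrm{PGL}(V)$. From now on, $G$ denotes the identity component of its Zariski closure, and $\Delta$ its intersection with $G$. Thus $\Delta$ has finite index in the preimage and is Zariski dense in $G$.

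**Lemma 6.** *Suppose $\Lambda$ is a $C^r$ submanifold, with $r\ge1$.*

1. *The projection $\Lambda\to\mathbb P(V)$ is a $C^r$ embedding.*
2. *$G$ is semisimple without compact factors, and acts irreducibly on $V$. Its highest restricted weight space $V_\chi=\mathbb Rv$ is a line. The orbit $G[v]$ is $G/P_\theta$, where $\theta=\{\alpha:(\chi,\alpha)>0\}$, and $\Lambda$ is the limit set of $\Delta$ in this orbit.*
3. *If $\Lambda=G[v]$, then $G$ has rank one, and $\Gamma$ acts properly and cocompactly on $G/K$.*

*Proof.* (1) The projection is defined and injective on $\Lambda$, by the first property above. The set where its differential has minimal rank is closed and invariant, so the rank is constant. An injective map of constant rank is an immersion.

(2) Let $W_0\subsetneq W_1\subset W$ be invariant under a finite-index subgroup of $\Gamma$. Repelling points are dense, so $W_1\not\subset\xi^*(\gamma^-)$ for some $\gamma$ in that subgroup. Then $W_1\supset\xi(\gamma^+)$, and minimality gives $W_1=W$. So $G$ is irreducible, and hence reductive.

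The group $G$ contains proximal elements. So its commutant is $\mathbb R$, it is semisimple, and $\dim V_\chi=1$. A simple factor that is compact, or on which $\chi$ vanishes, would fix $v$ and so act trivially on $V$. There is therefore no such factor.

The description of the stabilizer of $[v]$ is standard. The compact orbit $G[v]$ spans $V$, so it contains all attracting lines, and hence contains $\Lambda$. Since $\Lambda$ is $\Delta$-minimal, it is the limit set.

(3) By (F2), some element of $\Delta$ of infinite order lies in a conjugate $gMAg^{-1}$. It fixes the point $gV_{\chi'}\in\Lambda$ for each $\chi'$ in the Weyl orbit of $\chi$. An element of infinite order fixes only two points of $\partial\Gamma$, so this orbit has at most two elements. The orbit spans $\mathfrak a^*$ and sums to zero. Hence $\dim\mathfrak a=1$.

The group $\Gamma$ normalizes $G$, so it acts isometrically on $G/K$, whose boundary is $\Lambda\cong\partial\Gamma$. The action of $\Gamma$ on distinct triples of boundary points is proper and cocompact, and the action of $\mathrm{Isom}(G/K)$ on them is proper. So $\Gamma\to\mathrm{Isom}(G/K)$ has finite kernel and discrete cocompact image. ∎

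**Proof of Corollary C.** Every Anosov representation becomes projective Anosov after composition with a linear representation that embeds the flag manifold in projective space [GW, Proposition 4.3]. By Lemma 6(1),(2) and Theorem A, $\Lambda=G[v]$. Now apply Lemma 6(3). If $\rho$ is irreducible, then $V$ is the original vector space. ∎

## 6. Pseudo-hyperbolic spaces

A representation into $\mathrm{PO}(p,q)$ is $\mathbf H^{p,q-1}$-convex cocompact if and only if it is projective Anosov and its limit set is *negative* [DGK24, Theorem 1.24]. Negativity means that $\Lambda$ lifts to a cone $C$ of isotropic vectors in which non-proportional vectors have negative inner product.

Here $\xi^*(x)=\xi(x)^\perp$, so $W_0=W\cap W^\perp$. The space $V$ inherits a nondegenerate form, of signature $(a,b)$ say, and $G\subset\mathrm{SO}(V)$. We regard $\Lambda$ as a negative subset of $\mathbb P(V)$.

### 6.1. The models

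The map
$$(u,S)\longmapsto\begin{pmatrix}S&-u\\u^*&-\operatorname{tr}S\end{pmatrix}$$
identifies $V^n_{\mathbb K}$ with the traceless matrices that are self-adjoint for the Hermitian form of signature $(n,1)$. The quadratic form becomes $X\mapsto-\operatorname{Re}\operatorname{tr}X^2$.

This is the classical irreducible module of $\mathrm{SO}_0(n,1)$, $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ or $F_{4(-20)}$. If $\alpha$ is the simple restricted root, the highest weight is $2\alpha$, with multiplicity one. The orbit of the highest weight line is $\Lambda^n_{\mathbb K}$.

This orbit is negative. Indeed, let $u\ne u'$ be unit vectors with real inner product $t<1$. Multiplication by $uu^*$ is an orthogonal projection of $\mathbb K^n$ fixing $u$, so
$$\big\langle(u,uu^*),(u',u'u'^*)\big\rangle=2t-|(uu^*)u'|^2-1\le-(1-t)^2<0.$$

The module is proximal, so uniform lattices in these groups act as projective Anosov groups with limit set $\Lambda^n_{\mathbb K}$ [GW]. After adding a trivial negative definite summand, they are $\mathbf H^{p,q-1}$-convex cocompact for $p=dn$ and every $q\ge n+dn(n-1)/2$.

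For $\mathbb K\ne\mathbb R$, the fibres of $u\mapsto uu^*$ are spacelike spheres of positive dimension. So $\Lambda^n_{\mathbb K}$ is not null.

We will need a uniqueness statement. Let $V,V'$ be irreducible modules with the same highest restricted weight, each of multiplicity one. The submodule of $V\oplus V'$ generated by a pair of highest weight vectors has a one-dimensional highest weight space, so it is the graph of an isomorphism. The invariant form is unique up to a scalar, whose sign is fixed by negativity. Therefore:

**(U)** If $G$ has rank one, $\chi=2\alpha$ and $\Lambda=G[v]$, then $(V,\Lambda)\cong(V^n_{\mathbb K},\Lambda^n_{\mathbb K})$, where $G/K$ is the $\mathbb K$-hyperbolic $n$-space.

### 6.2. Proof of Theorem D

Let $k=\dim\Lambda\ge1$. The negative lift is continuous, since locally its sign is determined by pairing with one fixed vector. So $C\subset V$ is a $C^1$ submanifold of dimension $k+1$.

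Let $E_x$ be its tangent space along the ray over $x$. Then $\Lambda$ is null exactly when every $E_x$ is totally isotropic.

The two arguments in the next lemma are taken from [GM], [Bog, Proposition 3.2] and [Li].

**Lemma 7.** *Each $E_x$ is positive semidefinite. If every $E_x$ contains a totally isotropic subspace of dimension $b$, then $b=1$.*

*Proof.* For a $C^1$ curve $c$ in $C$,
$$\langle c(t)-c(0),c(t)-c(0)\rangle=-2\langle c(t),c(0)\rangle\ge0.$$
Dividing by $t^2$ and letting $t\to0$ gives the first claim.

Split $V=\mathbb R^a\oplus\mathbb R^b$ into positive and negative parts. A totally isotropic $b$-plane projects onto $\mathbb R^b$. So under the second hypothesis, the projection $C\to\mathbb R^b\setminus\{0\}$ is a submersion. Its image is open, and is the cone over a compact subset of $S^{b-1}$.

If $b\ge2$, the image is therefore everything. Then $C$ contains non-proportional vectors $(u,w)$ and $(u',-w)$, where $u,u',w$ are unit vectors. Their inner product is $u\cdot u'+1\ge0$, contradicting negativity. ∎

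If $\Lambda$ is null, then $2\le k+1\le b$. Lemma 7 excludes $k+1=b$, so $k\le b-2\le q-2$. This is case (a).

Assume from now on that $\Lambda$ is not null. Apply Lemma 6 and Proposition 1. Every $E_x$ is a $G$-translate of the $B$-invariant subspace
$$E=\mathfrak t\cdot v=\mathbb Rv\oplus\bigoplus_{\beta\in\Psi}\mathfrak g_{-\beta}\,v.$$

Weight vectors of nonzero weight are isotropic. Since $E$ is semidefinite, those in $E$ lie in its radical. The form does not vanish on $E$, so $E$ contains a vector $w$ of weight zero with $\langle w,w\rangle>0$. It follows that
$$\chi\text{ is a root, and }\ \mathfrak g_{-\chi}\subset\mathfrak t. \tag{5}$$
By the definition of $\theta$, a root $\beta$ has positive level exactly when $(\beta,\chi)>0$. In particular $\chi(H)\ge1$.

**Case 1: $\chi(H)\ge2$.** Let $\beta$ be any root of level one. Then $(\beta,\chi)>0$ and $\beta\ne\chi$, so $\chi-\beta$ is a root. It is positive, since it has positive level. By (R2), (5) and $\mathfrak n$-invariance,
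$$\mathfrak g_{-\beta}=[\mathfrak g_{\chi-\beta},\mathfrak g_{-\chi}]\subset\mathfrak t.$$

So $\mathfrak t$ contains the $P$-invariant subspace $\mathfrak g^{-1}\oplus\mathfrak p$, which generates $\mathfrak g$. Lemma 2 gives $\mathfrak t=\mathfrak g$ and $\Lambda=G[v]$.

By Lemma 6(3), $G$ has rank one and $\Gamma$ acts properly and cocompactly on $G/K$. The root $\chi$ has level at least two, so $\chi=2\alpha$. Since $2\alpha$ is a root, $G/K$ is not a real hyperbolic space. By (U), we are in case (c).

**Case 2: $\chi(H)=1$.** The module $V$ is generated from $v$ by $\mathfrak u^-$. So the eigenvalues of $H$ on $V$ are integers at most one, with eigenspaces $V^1=\mathbb Rv$ and $V^0=\mathfrak g^{-1}v$. The spectrum of $H\in\mathfrak{so}(V)$ is symmetric, so
$$V=V^1\oplus V^0\oplus V^{-1}.$$

The $\pm1$-eigenspaces of $\operatorname{ad}H$ on $\mathfrak{so}(V)$ have dimension $\dim V^0\le\dim\mathfrak g^{\pm1}$. They therefore equal $\mathfrak g^{\pm1}$. These two eigenspaces generate $\mathfrak{so}(V)$, so $\mathfrak g=\mathfrak{so}(a,b)$.

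The zero restricted weight space of $\mathbb R^{a,b}$ has dimension $|a-b|$ and is definite, with the sign of $a-b$. It contains $w$, so $a>b$. The sum $I$ of the positive weight spaces is thus totally isotropic of dimension $b$.

For $u\in I$, the map $z\mapsto\langle w,z\rangle u-\langle u,z\rangle w$ belongs to $\mathfrak n$ and sends $w$ to $\langle w,w\rangle u$. Hence $I\subset E$, and Lemma 7 gives $b=1$.

Now $\chi$ is the only positive root, so (5) gives $\mathfrak t=\mathfrak g$. Thus $\Lambda=\partial\mathbf H^a$. Together with Lemma 6(3), this is case (b). ∎

### 6.3. Proof of Corollary E

In all three parts $\Lambda$ is $C^1$ of dimension $p-1$. So $E$ is positive semidefinite of dimension $p$, which gives $a\ge p$. On the other hand, $a+\dim W_0\le p$. Hence $W_0=0$, the space $W=V$ has signature $(p,b)$, and $W^\perp$ is negative definite.

**(1)** Case (a) of Theorem D is impossible, because $p-1>q-2$. In case (b), $\rho$ is Fuchsian. In case (c),
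$$dn=p\ge q\ge n+dn(n-1)/2,$$
which forces $n=2$ and $d+2\le q\le2d$.

For $n=2$, the traceless part of $uu^*$ has norm $1/\sqrt2$, and its direction is the Hopf map $h(u)$. Dividing the quadratic form by two and choosing orthonormal coordinates gives the stated formula. By §6.1, all these cases occur.

**(2)** When $p>q$, the exceptions in (1) are $p=8$ with $6\le q\le7$, and $p=16$ with $10\le q\le15$. They are realized by uniform lattices in $\mathrm{Sp}(2,1)$ and $F_{4(-20)}$. These representations are not Fuchsian, since their limit sets span subspaces of negative index $6$ and $10$.

**(3)** By Theorem A and Lemma 6, $G$ has rank one, $\Lambda=G[v]$, and $E=\mathfrak gv$. Let $\beta\in\{\alpha,2\alpha\}$ be the longest positive root.

Under an $\mathfrak{sl}_2$-triple for $\beta$, the vector $v$ generates an irreducible module containing $V_{-\chi}$. The invariant symmetric form is nonzero on this module, so its highest weight is even. Thus $\chi=j\beta$ for an integer $j\ge1$, and all weights of $E$ are at least $(j-1)\beta\ge0$.

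Let $I$ be the sum of the positive weight spaces of $V$. Then $I$ is totally isotropic and orthogonal to $E$, so $E+I$ is positive semidefinite. Since $\dim E=p$, it follows that $I\subset E$.

The space $\mathfrak g_{-\alpha}$ generates $\mathfrak n^-$, so all of $\chi,\chi-\alpha,\dots,-\chi$ are weights of $V$. In particular $\alpha$ is a weight of $I$, and hence of $E$. This gives $(j-1)\beta\le\alpha$.

Either $\chi=\beta=\alpha$, or $\chi=2\alpha$. In the first case $V$ is the standard module of $\mathfrak{so}(p,1)$, and $\rho$ is Fuchsian. In the second case (U) applies. ∎

## References

- [Ben97] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
- [Ben04] Y. Benoist, *Convexes divisibles I*, in Algebraic Groups and Arithmetic, Tata Institute, 2004.
- [BQ] Y. Benoist, J.-F. Quint, *Random walks on projective spaces*, Compos. Math. 150 (2014).
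- [BK] J. Beyrer, F. Kassel, *$\mathbb H^{p,q}$-convex cocompactness and higher higher Teichmüller spaces*, arXiv:2305.15031.
- [Bog] N. Bogachev, *$C^1$-rigidity of $\mathbb H^{p,q}$-convex cocompact representations of Gromov hyperbolic groups*, arXiv:2611.03539.
- [COZ] R. Canary, H. Oh, A. Zimmer, *Bi-Lipschitz rigidity of discrete subgroups*, arXiv:2405.00249.
- [DGK18] J. Danciger, F. Guéritaud, F. Kassel, *Convex cocompactness in pseudo-Riemannian hyperbolic spaces*, Geom. Dedicata 192 (2018).
- [DGK24] J. Danciger, F. Guéritaud, F. Kassel, *Convex cocompact actions in real projective geometry*, Ann. Sci. Éc. Norm. Supér. 57 (2024).
- [ELO] S. Edwards, M. Lee, H. Oh, *Anosov groups: local mixing, counting and equidistribution*, Geom. Topol. 27 (2023).
- [GM] O. Glorieux, D. Monclair, *Regularity of limit sets of AdS quasi-Fuchsian groups*, arXiv:1809.10639.
- [GR] Y. Guivarc'h, A. Raugi, *Actions of large semigroups and random walks on isometric extensions of boundaries*, Ann. Sci. Éc. Norm. Supér. 40 (2007).
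- [GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).
- [Kn] A. Knapp, *Lie Groups Beyond an Introduction*, 2nd ed., Birkhäuser, 2002.
- [KP] I. Kim, P. Pansu, *Density of Zariski density for surface groups*, Duke Math. J. 163 (2014).
- [Li] K. Li, *Topological obstruction for Anosov representations into $\mathrm{PO}(p,q)$*, arXiv:2610.20197.
- [PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).
- [PSW] M. B. Pozzetti, A. Sambarino, A. Wienhard, *Conformality for a robust class of non-conformal attractors*, J. Reine Angew. Math. 774 (2021).
- [Wi] D. Winter, *Mixing of frame flow for rank one locally symmetric spaces and measure classification*, Israel J. Math. 210 (2015).
- [Zi] A. Zimmer, *Projective Anosov representations, convex cocompact actions, and rigidity*, arXiv:1704.08582.
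- [ZZ] T. Zhang, A. Zimmer, *Regularity of limit sets of Anosov representations*, arXiv:1903.11021.
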